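# Simultaneous reduction of CM elliptic curves and the Michel–Venkatesh conjectures for any number of factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the reductions of the CM elliptic curves of discriminant $-D$ at any number of supersingular primes $p_1,\dots,p_n$ become jointly equidistributed. No auxiliary splitting condition is imposed, and the primes may vary in the essentially optimal range $p_1\cdots p_n\le D^{1/2-\varepsilon}$. More generally, we prove the simultaneous equidistribution conjecture and the mixing conjecture of Michel and Venkatesh for CM points over $\mathbb Q$, with any number of factors. The analytic input is the recently established zero-free half-plane for Hecke $L$-functions. For three or more factors the results were not known even under GRH.

## 1. Introduction

Throughout, $\mathcal O$ is the order of discriminant $-D$ and conductor $f$ in an imaginary quadratic field $K$, and $h=\#\operatorname{Pic}(\mathcal O)$. Recall that $h=D^{1/2+o(1)}$.

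### 1.1. Supersingular reduction

Let $p\nmid f$ be a prime that does not split in $K$, and fix a prime of $\overline{\mathbb Q}$ above it. By Deuring's theorem, the $h$ elliptic curves with CM by $\mathcal O$ reduce into the set $\mathrm{SS}_p$ of supersingular curves over $\overline{\mathbb F}_p$. This set carries the probability measure
$$\nu_p(E)=\frac{24}{(p-1)\,\#\operatorname{Aut}E}.$$
Michel [Mi] and Elkies–Ono–Yang [EOY] proved that the reduction map is onto when $p$ is fixed and $-D$ is a large fundamental discriminant.

This raises two questions. How large may $p$ be in terms of $D$? Are the reductions at different primes independent?

**Theorem 1.** *For every $n\ge1$ there are $c,C>0$ with the following property. Let $p_1,\dots,p_n$ be distinct primes that do not split in $K$ and do not divide $f$, and put $P=p_1\cdots p_n$. Let $\operatorname{red}$ be the simultaneous reduction map from the curves with CM by $\mathcal O$ to $\prod_i\mathrm{SS}_{p_i}$. Then*
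$$\sum_{(E_1,\dots,E_n)}\left|\frac{\#\operatorname{red}^{-1}(E_1,\dots,E_n)}{h}-\prod_i\nu_{p_i}(E_i)\right|\le C(\log D)^C\Big(\frac hP\Big)^{-c/\log\log D}.$$

The right side tends to zero once $h\ge P\exp(C'(\log\log D)^2)$, for a suitable $C'=C'(n)$. The target has $\asymp_n P$ elements, so equidistribution is impossible unless $h\gg_n P$.

**Corollary.** *There is $C_1=C_1(n)$ such that, if $D\ge P^{C_1\log\log 3P}$, then every tuple in $\prod_i\mathrm{SS}_{p_i}$ is the reduction of at least $h/(2P)$ curves with CM by $\mathcal O$.*

### 1.2. The Michel–Venkatesh conjectures

A hat denotes tensor product with $\widehat{\mathbb Z}$. Let $B$ be a quaternion algebra over $\mathbb Q$ of discriminant $d_B$, and let $R\subset B$ be an Eichler order of level $N$. The set
$$S_B=\{z\in B\otimes\mathbb R: z^2=-1\}$$
is a sphere if $B$ is definite and a pair of hyperbolic planes otherwise. The group $B^\times$ acts on it isometrically by conjugation. Put
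$$Y(R)=B^\times\backslash\big(S_B\times\widehat B^\times/\widehat R^\times\big),\qquad V(R)=N\prod_{p\mid d_B}(p-1)\prod_{p\mid N}(1+1/p).$$
Thus $Y(R)$ is a modular curve, a Shimura curve, or a finite union of finite quotients of the sphere.

On a product of such spaces, $\nu$ denotes the normalized Riemannian volume. We use the maximum of the distances in the factors, with different components at infinite distance. For a function $F$, we write $\|F\|$ for the larger of $\sup|F|$ and the Lipschitz constant of $F$.

A *CM point of discriminant $-D$* is a point $x=[z_\iota,g]$, where $\iota:K\to B$ is an embedding, $z_\iota=\iota(\sqrt{-D})/\sqrt D$, and $\iota(K)\cap g\widehat Rg^{-1}=\iota(\mathcal O)$. The group $\operatorname{Pic}(\mathcal O)=K^\times\backslash\widehat K^\times/\widehat{\mathcal O}^\times$ acts on these points by $tx=[z_\iota,\iota(t)g]$.

**Theorem 2 (simultaneous equidistribution).** *Let $B_1,\dots,B_n$ be pairwise non-isomorphic, let $R_i\subset B_i$ be Eichler orders, and put $V=\prod_i V(R_i)$. Let $x_i\in Y(R_i)$ be CM points of discriminant $-D$. For every $F$ on $\prod_i Y(R_i)$ with $\|F\|\le1$,*
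$$\Big|\frac1h\sum_{t\in\operatorname{Pic}(\mathcal O)}F(tx_1,\dots,tx_n)-\nu(F)\Big|\le C(\log D)^C\Big(\frac hV\Big)^{-c/\log\log D}.$$
*The constants $c,C>0$ depend only on $n$ and on those $B_i$ that are indefinite.*

For $s\in\operatorname{Pic}(\mathcal O)$, let $M(s)$ be the least norm of an integral ideal in the class $s$.

**Theorem 3 (mixing of all orders).** *Fix quaternion algebras $B_1,\dots,B_n$ with maximal orders $R_i$. Let $-D\to-\infty$ through fundamental discriminants. For each $D$, choose CM points $x_i\in Y(R_i)$ of discriminant $-D$ and classes $s_i\in\operatorname{Pic}(\mathcal O)$. Whenever $i\ne j$ and $B_i\cong B_j$, assume that*
$$(B_i,R_i,x_i)=(B_j,R_j,x_j)\qquad\text{and}\qquad M(s_i/s_j)\to\infty .$$
*Then the points $(ts_1x_1,\dots,ts_nx_n)$, $t\in\operatorname{Pic}(\mathcal O)$, equidistribute in $\prod_i Y(R_i)$ with respect to $\nu$.*

*If all these $M(s_i/s_j)$ exceed $D^\eta$ for a fixed $\eta>0$, the error for $\|F\|\le1$ is $O(\exp(-c\log D/\log\log D))$ for some $c>0$.*

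The case $n=2$, $B_1=B_2$ is the mixing conjecture [MV, Conjecture 2] for CM points. The condition on $M$ is necessary, since otherwise a subsequence is trapped in a fixed Hecke correspondence.

For $B_i=M_2(\mathbb Q)$, the theorem concerns $n$-tuples of singular moduli with a common fundamental discriminant. It says that their Galois orbits equidistribute in $Y(1)^n$ whenever the minimal isogeny degrees between the coordinates tend to infinity.

### 1.3. Previous results

* **One factor.** For a fixed space, equidistribution is Duke's theorem [Du] and its variants [Mi, EOY]. Liu–Masri–Young [LMY] proved that reduction at one inert prime is surjective for $D\gg p^{18+\varepsilon}$. For $n=1$ their range is better than that of our Corollary.
* **Distinct algebras, any $n$.** Aka–Luethi–Michel–Wieser [ALMW] proved equidistribution for fixed spaces, without a rate, provided that two fixed auxiliary primes split in $K$. They use the joinings theorem of Einsiedler–Lindenstrauss [EL], and note that their argument cannot remove the splitting condition even under GRH.
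* **Distinct algebras, $n=2$.** Blomer–Brumley [BB] removed the splitting condition under GRH. Blomer–Brumley–Radziwiłł [BBR] need only a small zero-free region for $L(s,\chi_{-D})$, which [OAI] now supplies. Both papers treat fixed algebras and save at most a power of $\log D$.
* **Mixing.** After partial results in [ElMV], Khayutin [Kh] proved the conjecture assuming two fixed split primes and no Siegel zeros. Blomer–Brumley–Khayutin [BBK] proved the case $n=2$ under GRH for automorphic $L$-functions. For indefinite $B$ they also assume the Ramanujan conjecture, and on the modular curve they treat only the discrete spectrum.

The following are new here:

1. For $n\ge3$, the removal of all splitting conditions. To my knowledge this was open even under GRH.
2. The mixing conjecture for CM points, with no splitting condition and without GRH or the Ramanujan conjecture.
3. For $n\ge 2$, the saving $\exp(-c\log D/\log\log D)$.
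4. The essentially optimal uniformity in the primes $p_i$.

We do not treat real quadratic fields.

### 1.4. The analytic input

We use the following recent result as a black box.

**Theorem Z** ([CT, Theorem 1.1 and Corollary 1.2]; [Liu, Main Theorem]). *For every number field $K$ and every finite-order Hecke character $\chi$ of $K$, the function $L(s,\chi)$ has no zero with $\operatorname{Re}s>31/32$.*

These preprints of October 2026 extend the quasi-Riemann hypothesis of [OAI]. We need only imaginary quadratic $K$, and any fixed constant less than $1$ in place of $31/32$ would serve. The other inputs are classical, apart from the adelic multiple mixing theorem of [GTT], which is used only for Theorem 3. We use neither subconvexity nor measure classification.

### 1.5. The idea

By Theorem Z, an average over the class group is well approximated by an average over the translates of one typical point by the subproducts of a short list of small split primes.

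By the pigeonhole principle, two typical points are close to each other at all of these primes, in all $n$ factors. Their displacement at any other prime $\ell$ commutes with the translations. It therefore almost preserves the class group average.

This displacement comes from global quaternions, whose invariants are integers of size $O(D)$. So it can be degenerate modulo only $O(\log D)$ primes $\ell$. At any other small split prime we obtain almost invariance under the full Hecke operator of the product, and equidistribution follows.

Several ingredients have precedents. Extra invariance from a commuting ergodic action goes back to Katok–Spatzier [KS]. Typical points obtained from a spectral gap appear in [EiMV], and expansion in class groups in [JMV]. Edixhoven [Ed] used Hecke correspondences at small split primes for the André–Oort conjecture. The invariant in §2 is the one in Linnik's basic lemma and in [GZ, Kh]. The treatment of small shifts in §5 follows the strategy of [ElMV].

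## 2. Three lemmas

Right translation by $g$ is an isometry from $Y(B\cap g\widehat Rg^{-1})$ to $Y(R)$. When studying the orbit of one CM point we may therefore assume that
$$K\subset B,\qquad R\cap K=\mathcal O,\qquad x=[z,1],\qquad z=\sqrt{-D}/\sqrt D.$$
We then call the Eichler order $R$ *adapted*. In this section $R$ is adapted.

Write $B=K\oplus K\mathbf j$, where $\mathbf j\alpha=\bar\alpha\mathbf j$ for $\alpha\in K$ and $\mathbf j^2=\lambda\in\mathbb Q^\times$. For invertible $\gamma=\alpha+\beta\mathbf j$, define
$$\xi(\gamma)=\frac{\mathrm N\alpha}{\operatorname{Nr}\gamma}=\frac{\mathrm N\alpha}{\mathrm N\alpha-\lambda\,\mathrm N\beta}.$$
This function is invariant under left and right multiplication by $K^\times$. The same definition and invariance hold over each $\mathbb Q_p$. If $K_p$ is the diagonal subalgebra of $B_p=M_2(\mathbb Q_p)$, then
$$\xi\begin{pmatrix}a&b\\c&d\end{pmatrix}=\frac{ad}{ad-bc}.\tag{1}$$

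**Lemma 4.** *Let $t,t'\in\widehat K^\times$ and $\gamma\in B^\times$ satisfy $k:=t^{-1}\gamma t'\in\widehat R^\times$. Put $m=D\xi(\gamma)$.*

*(a) We have $\xi(k_p)=\xi(\gamma)$ for all $p$, and $m\in\mathbb Z$. If $\operatorname{dist}(\gamma z\gamma^{-1},z)\le1$, then $0\le m\le2D$.*

*(b) If $m=D$, then $[t]=[t']$ in $\operatorname{Pic}(\mathcal O)$. For a given $[t]$, at most one class $[t']$ can occur with $m=0$.*

*(c) If $m\notin\{0,D\}$, then $m$ and $D$ determine the isomorphism class of $B$. Within $B^\times$, they determine the double coset $K^\times\gamma K^\times$.*

*Proof.* (a) The first claim follows from bi-invariance. If $\alpha+\beta\mathbf j\in R_p$, then $\operatorname{Tr}(\alpha\mathcal O_p)\subset\mathbb Z_p$. Hence $\alpha\in\mathcal O_p/\sqrt{-D}$, and
$$D\,\mathrm N\alpha\in\mathbb Z_p,\qquad D\lambda\,\mathrm N\beta\in\mathbb Z_p.\tag{2}$$
Applying this to $k_p$ for all $p$ gives $m\in\mathbb Z$.

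Conjugation by $z$ sends $\alpha+\beta\mathbf j$ to $\alpha-\beta\mathbf j$. It follows that
$$2\xi(\gamma)-1=\tfrac12\operatorname{tr}(z\gamma z^{-1}\gamma^{-1}).$$
The right side is the inner product of $z$ and $\gamma z\gamma^{-1}$. When these points are at distance $\delta\le1$, it equals $\cos\delta$ or $\cosh\delta$. Thus $0\le\xi(\gamma)\le2$.

(b) If $m=D$, then $\gamma\in K^\times$, so $k\in\widehat K^\times\cap\widehat R^\times=\widehat{\mathcal O}^\times$. If $m=0$, then $\gamma\in K\mathbf j$. Suppose also that $k'=t^{-1}\gamma't''\in\widehat R^\times$ with $\gamma'\in K\mathbf j$. Then $\gamma^{-1}\gamma'\in K^\times$, so $k^{-1}k'=t'^{-1}\gamma^{-1}\gamma't''$ lies in $\widehat{\mathcal O}^\times$. Hence $[t']=[t'']$.

(c) Write $\gamma=\alpha+\beta\mathbf j$, where now $\alpha\beta\ne0$. We have $(\xi-1)/\xi=\lambda\,\mathrm N(\beta/\alpha)$. So $\xi$ determines $\lambda$ modulo norms from $K$, and hence determines $B$.

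If $\gamma'=\alpha'+\beta'\mathbf j$ has the same invariant, then $\alpha'\beta/(\alpha\beta')$ has norm $1$. By Hilbert 90 it equals $\tau'/\bar\tau'$ for some $\tau'\in K^\times$. With $\tau=\alpha'/(\alpha\tau')$ we get $\gamma'=\tau\gamma\tau'$. ∎

Formula (1) also defines $\xi$ on $\mathrm{PGL}_2(\mathbb F_\ell)$.

**Lemma 5.** *Let $\ell\ge7$ be prime, and let $T\subset\mathrm{PGL}_2(\mathbb F_\ell)$ be the diagonal torus. Suppose that $k_1,\dots,k_n\in\mathrm{PGL}_2(\mathbb F_\ell)$ have pairwise distinct invariants $\xi(k_i)\notin\{0,1\}$. Then the group $H$ generated by $(k_1,\dots,k_n)$ and the elements $(\tau,\dots,\tau)$, $\tau\in T$, contains $\mathrm{PSL}_2(\mathbb F_\ell)^n$. In particular, $H$ is transitive on $\mathbb P^1(\mathbb F_\ell)^n$.*

*Proof.* We use Dickson's classification [Se, §2]. A subgroup of $\mathrm{PGL}_2(\mathbb F_\ell)$ not containing $\mathrm{PSL}_2$ either fixes a point of $\mathbb P^1(\mathbb F_\ell)$, or is cyclic or dihedral, or is $A_4$, $S_4$ or $A_5$.

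Suppose such a subgroup contains $T$, which is cyclic of order greater than $5$. Then it fixes $0$ or $\infty$, or it normalizes $T$. In either case each of its elements has a zero entry. But all four entries of $k_i$ are nonzero. So $\langle T,k_i\rangle$ contains $\mathrm{PSL}_2$ and $T$, and therefore equals $\mathrm{PGL}_2$.

Now project $H$ to two coordinates $i\ne j$. By Goursat's lemma, the image either contains $\mathrm{PSL}_2\times1$ or is the graph of an automorphism of $\mathrm{PGL}_2(\mathbb F_\ell)$. Every such automorphism is inner. This one would fix $T$ pointwise, so it would be conjugation by an element of $T$. That gives $\xi(k_i)=\xi(k_j)$, which is excluded.

Thus, for each $j\neq i$, the elements of $H$ with trivial $j$th coordinate realize all of $\mathrm{PSL}_2$ in the $i$th coordinate. Take iterated commutators over $j\ne i$. Since $\mathrm{PSL}_2$ is perfect, $H$ contains the $i$th copy of $\mathrm{PSL}_2$. ∎

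**Lemma 6.** *Let $0<\rho\le1$.*

*(a) The points $tx$, $t\in\operatorname{Pic}(\mathcal O)$, can be partitioned into $O(V(R)\rho^{-2}\log D)$ sets of diameter at most $\rho$.*

*(b) The ball of radius $\rho$ about any $tx$ has measure $\gg\rho^2/(V(R)\sqrt D)$.*

*The constants are absolute for definite $B$, and depend only on $B$ otherwise.*

*Proof.* For definite $B$, the components of $Y(R)$ are quotients $\Gamma_a\backslash S^2$ with $\#\Gamma_a\le12$. Eichler's mass formula gives $\sum_a1/\#\Gamma_a=V(R)/12$. So there are at most $V(R)$ components, each of measure at least $1/V(R)$. Both claims follow.

For indefinite $B$, choose a maximal order $R_0\supset R$. Then $Y(R)$ is an orbifold cover of $Y(R_0)$ of degree at most $V(R)$, and $Y(R_0)$ depends only on $B$. If $Y(R_0)$ is compact, both claims follow.

Otherwise $Y(R_0)=\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$. Our points project to CM points whose discriminant divides $D$, so they have height at most $\sqrt D$ in the standard fundamental domain. That region is covered by $O(\rho^{-2}\log D)$ discs of diameter $\rho$. A disc of radius at most $1$ centred in it maps to $Y(R_0)$ with multiplicity $O(\sqrt D)$. ∎

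## 3. The main estimate

Let $R_i\subset B_i$, $1\le i\le n$, be adapted Eichler orders. The algebras need not be distinct. Put $Y=\prod_i Y(R_i)$, $V=\prod_i V(R_i)$ and $U=\prod_i\widehat R_i^\times$.

We write functions on $Y$ as $F(w,g)$, with $w\in\prod_i S_{B_i}$ and $g\in\prod_i\widehat B_i^\times$. Let $z=(z_i)$ be the tuple of base points, and embed $\widehat K^\times$ diagonally. The group $\mathcal T=K^\times\backslash\widehat K^\times$ is profinite, and we give it its Haar probability measure. The class group average is
$$\mu(F)=\int_{\mathcal T}F(z,t)\,dt.$$

Call a pair $([t],[t'])\in\operatorname{Pic}(\mathcal O)^2$ *linked* if there are $i\ne j$, $\gamma_i\in B_i^\times$ and $\gamma_j\in B_j^\times$ such that
$$t^{-1}\gamma_it'\in\widehat R_i^\times,\qquad t^{-1}\gamma_jt'\in\widehat R_j^\times,\qquad \xi(\gamma_i)=\xi(\gamma_j)\in(0,2]\setminus\{1\}.$$
Let $W$ be the number of linked pairs, and put
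$$Z=\frac{h^2}{V(h+W)}.$$

**Proposition 7.** *If $\|F\|\le1$, then*
$$|\mu(F)-\nu(F)|\le C(\log D)^C Z^{-c/\log\log D},$$
*where $c,C>0$ depend only on $n$ and the indefinite $B_i$.*

*Proof.* Implied constants have the same dependence as $c$ and $C$. We may assume that $D$ is large and $Z\ge(\log D)^{2n+1}$, since otherwise the bound is trivial.

Then $V\le h\le D$ and $Z\le h\le D$. The reduced discriminant of $R_i$ is at most $2V(R_i)^2$. So $\Delta=D\prod_i\operatorname{disc}R_i$ satisfies $\log\Delta\ll\log D$. Set
$$y=(\log D)^{100},\qquad L=\Big\lfloor\frac{\log Z}{4n\log 3y}\Big\rfloor,\qquad\rho=(3/4)^{L/2},\qquad\sigma=(3y)^{(n+1)/2}\rho.$$

**Step 1: small split primes.** Let $\Lambda$ be the set of primes in $(y,2y]$ that split in $K$ and do not divide $\Delta$. For a prime $\mathfrak q$ of $K$ above $q\in\Lambda$, let $a_{\mathfrak q}$ be the idele equal to $q$ at $\mathfrak q$ and to $1$ elsewhere. Choose $\mathfrak q$ at random among these primes, with probability proportional to $\log q$. We claim that
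$$\sum_{\ell\in\Lambda}\log\ell\sim y/2\qquad\text{and}\qquad|\mathbb E\,\chi(a_{\mathfrak q})|\le\tfrac12\tag{3}$$
for every nontrivial character $\chi$ of $\mathcal T$ whose conductor divides $f\ell$ for some $\ell\in\Lambda$.

These are finite-order Hecke characters, and their $L$-functions have conductor at most $D\ell^2$. For such $\chi$, and for $\chi=1$, Theorem Z and the explicit formula [IK, Chapter 5] give
$$\sum_{y<\mathrm N\mathfrak q\le2y}\chi(\mathfrak q)\log\mathrm N\mathfrak q=\mathbf 1_{\chi=1}\,y+O\big(y^{31/32}(\log D)^2\big).$$
The error is $o(y)$. Primes of degree two and primes dividing $\ell\Delta$ contribute $O(\sqrt y\log y+\log D)=o(y)$. This proves (3).

**Step 2: Hecke operators.** For each $\ell\in\Lambda$ fix a prime $\mathfrak l\mid\ell$. Identify each $R_{i,\ell}$ with $M_2(\mathbb Z_\ell)$ so that $(a,d)\in K_{\mathfrak l}\times K_{\bar{\mathfrak l}}$ becomes $\operatorname{diag}(a,d)$.

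For $v=(v_i)\in\mathbb P^1(\mathbb F_\ell)^n$, choose $g_v\in\mathrm{GL}_2(\mathbb Q_\ell)^n$ whose $i$th component maps $\mathbb Z_\ell^2$ onto the preimage of the line $v_i$. Define
$$F_{\ell,v}(w,g)=F(w,gg_v),\qquad T_\ell F=(\ell+1)^{-n}\sum_vF_{\ell,v}.$$
The functions $F_{\ell,v}$ are invariant under $\prod_i B_i^\times$, and
$$F_{\ell,v}(w,gk)=F_{\ell,k_\ell v}(w,g)\qquad(k\in U).\tag{4}$$

The operator $T_\ell$ is the tensor product of the usual averaging Hecke operators on the $Y(R_i)$. It preserves $\nu(F)$ and does not increase $\|F\|$. Moreover,
$$\|T_\ell F-\nu(F)\|_{L^2}\le\tfrac12\|F-\nu(F)\|_{L^2}.\tag{5}$$
Indeed, $\operatorname{Nr}\widehat R_i^\times=\widehat{\mathbb Z}^\times$, so the only one-dimensional representation contributing to $L^2(Y(R_i))$ is the trivial one. On its orthogonal complement the Hecke operator has norm at most $(\ell^{3/4}+\ell^{1/4})/(\ell+1)\le\frac12$. This follows from the Jacquet–Langlands correspondence and [GJ], the continuous spectrum being tempered.

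Put
$$\varphi_{\ell,v}(t)=F_{\ell,v}(z,t),\qquad \Phi_\ell(v)=\int_{\mathcal T}\varphi_{\ell,v}(t)\,dt.$$
The mean of $\Phi_\ell(v)$ over $v$ is $\mu(T_\ell F)$. There is a point $v_0$ for which we may take $g_{v_0}=a_{\mathfrak l}$. Translation invariance on $\mathcal T$, together with (4), gives
$$\Phi_\ell(v_0)=\mu(F),\qquad\Phi_\ell(\tau v)=\Phi_\ell(v)\quad(\tau\in T).\tag{6}$$
Here the torus $T$ acts diagonally, as in Lemma 5.

Steps 3–5 show that for every $F$ with $\|F\|\le1$ there is $\ell\in\Lambda$ such that
$$|\mu(F)-\mu(T_\ell F)|\le4(3y)^{2n}\rho.\tag{7}$$

**Step 3: typical classes.** Choose $\mathfrak q_1,\dots,\mathfrak q_L$ independently as in Step 1, and let $q_1,\dots,q_L$ be their norms. For $e\in\{0,1\}^L$ put $\omega_e=\prod_ra_{\mathfrak q_r}^{e_r}$. For a function $\varphi$ on $\mathcal T$, put
$$A\varphi(t)=2^{-L}\sum_e\varphi(t\omega_e).$$
The operator $A$ multiplies a character $\chi$ by $\prod_r(1+\chi(a_{\mathfrak q_r}))/2$. For $\chi$ as in (3), the expected squared modulus of this factor is
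$$\Big(\frac{1+\operatorname{Re}\mathbb E\,\chi(a_{\mathfrak q})}2\Big)^L\le\rho^2.$$

By (4), $\varphi_{\ell,v}$ is a linear combination of characters of conductor dividing $f\ell$. It is bounded by $1$. Define
$$\mathcal E(t)=\sum_{\ell\in\Lambda}\sum_v|A\varphi_{\ell,v}(t)-\Phi_\ell(v)|^2 .$$
This sum has at most $(3y)^{n+1}$ terms, so Parseval's identity gives $\mathbb E\int_{\mathcal T}\mathcal E\le\sigma^2$. Fix a choice of the $\mathfrak q_r$ for which $\int_{\mathcal T}\mathcal E\le\sigma^2$.

By (4) and (6), multiplying $t$ by an element of $\widehat{\mathcal O}^\times$ only permutes the terms of $\mathcal E(t)$. So $\mathcal E$ is a function on $\operatorname{Pic}(\mathcal O)$. Call $[t]$ *typical* if $\mathcal E(t)\le2\sigma^2$. At least $h/2$ classes are typical.

**Step 4: two nearby typical classes.** Let
$$R_i'=B_i\cap\bigcap_e\omega_e\widehat R_i\omega_e^{-1}.$$
At each prime $q_r$, the maximal orders being intersected form a segment in the apartment of the diagonal torus. So $R_i'$ is an adapted Eichler order, whose level is $q_1\cdots q_L$ times that of $R_i$. In particular $V(R_i')\le(3y)^LV(R_i)$.

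Apply Lemma 6(a) to each $R_i'$ and take the common refinement. This partitions $\operatorname{Pic}(\mathcal O)$ into $J$ cells, where
$$J\ll V(3y)^{nL}\rho^{-2n}(\log D)^n\le VZ^{1/2}(\log D)^n.$$
If $[t]$ and $[t']$ lie in the same cell, there are $\gamma_i\in B_i^\times$ with
$$k_i:=t^{-1}\gamma_it'\in\widehat{R_i'}^{\times},\qquad\operatorname{dist}(\gamma_iz_i\gamma_i^{-1},z_i)\le\rho.\tag{8}$$
By Lemma 4(a), $m_i=D\xi(\gamma_i)$ is an integer in $[0,2D]$.

By Cauchy–Schwarz, the number of ordered pairs of typical classes that share a cell is at least
$$\frac{h^2}{4J}\gg\frac{(h+W)Z^{1/2}}{(\log D)^n}\ge(h+W)(\log D)^{1/2}.$$
By Lemma 4(b), at most $(n+1)h$ of these pairs have some $m_i\in\{0,D\}$. Among the remaining pairs, those with $m_i=m_j$ for some $i\ne j$ are linked, so there are at most $W$ of them.

Since $D$ is large, we can fix typical classes $[t],[t']$ and elements as in (8) for which the $m_i$ are pairwise distinct and different from $0$ and $D$.

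**Step 5: almost invariance.** The integer
$$q_1\cdots q_L\prod_im_i(D-m_i)\prod_{i<j}(m_i-m_j)$$
is nonzero, and the logarithm of its absolute value is $O(\log D)$. By (3), some $\ell\in\Lambda$ does not divide it. Fix this $\ell$, and write $\gamma=(\gamma_i)$ and $k=(k_i)$.

By the definition of $R_i'$, each $\omega_e^{-1}k\omega_e$ lies in $U$. Its $\ell$-component is $k_\ell$, because $\ell$ is none of the $q_r$. Since $\gamma t'=tk$, equations (4) and (8) give
$$\varphi_{\ell,v}(t'\omega_e)=F_{\ell,v}(\gamma z\gamma^{-1},tk\omega_e)=F_{\ell,k_\ell v}(\gamma z\gamma^{-1},t\omega_e),$$
and the last expression is within $\rho$ of $\varphi_{\ell,k_\ell v}(t\omega_e)$.

Average over $e$, and use that both classes are typical. For every $v$ we obtain
$$|\Phi_\ell(v)-\Phi_\ell(k_\ell v)|\le2\sqrt2\,\sigma+\rho\le4\sigma.\tag{9}$$

The reductions of the $k_{i,\ell}$ modulo $\ell$ have invariants $m_i/D$. By the choice of $\ell$, these are pairwise distinct and different from $0$ and $1$ in $\mathbb F_\ell$. By Lemma 5, every $v$ can be reached from $v_0$ by successively applying $k_\ell$ and elements of $T$. A shortest such path has fewer than $(\ell+1)^n\le(3y)^n$ steps.

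By (6) and (9), it follows that
$$|\Phi_\ell(v)-\mu(F)|\le4(3y)^n\sigma\le4(3y)^{2n}\rho$$
for all $v$. Averaging over $v$ proves (7).

**Step 6: iteration.** Put $Q=\lceil(\log D)^2\rceil$ and apply (7) $Q$ times, choosing a prime afresh each time. We obtain a function $G=T_{\ell_Q}\cdots T_{\ell_1}F$ with $\|G\|\le1$ and
$$|\mu(F)-\mu(G)|\le4Q(3y)^{2n}\rho.$$
By (5), $\|G-\nu(F)\|_{L^2}\le2^{-Q}$.

Suppose that $|G-\nu(F)|=2r>0$ at a point $[z,t]$. Then $r\le1$, and $|G-\nu(F)|\ge r$ on the ball of radius $r$ about that point. Lemma 6(b) gives
$$r^{2n+2}\ll VD^{n/2}4^{-Q},$$
so $r\ll1/D$. Hence $|\mu(G)-\nu(F)|\ll1/D$.

Finally, $Q(3y)^{2n}\le(\log D)^{C}$, and both $\rho$ and $1/D$ are $O(Z^{-c/\log\log D})$, for suitable $c$ and $C$. ∎

## 4. Distinct algebras

*Proof of Theorem 2.* We may assume that the orders are adapted. By Lemma 4(c), a linked pair would force $B_i\cong B_j$ for some $i\neq j$. So $W=0$ and $Z=h/V$. Apply Proposition 7. ∎

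*Proof of Theorem 1.* We use Deuring's correspondence; see [Gr], [EOY, §3] and [ALMW]. Fix a curve $E$ with CM by $\mathcal O$, and let $\widetilde E_i$ be its reduction at the chosen prime above $p_i$. Then $R_i=\operatorname{End}\widetilde E_i$ is a maximal order in the algebra $B_i$ ramified exactly at $p_i$ and $\infty$. Reduction of endomorphisms embeds $K$ in $B_i$, and $R_i\cap K=\mathcal O$ because $p_i\nmid f$.

The map $I\mapsto I\otimes_{R_i}\widetilde E_i$ identifies the set of right ideal classes $B_i^\times\backslash\widehat B_i^\times/\widehat R_i^\times$ with $\mathrm{SS}_{p_i}$. This is the set of components of $Y(R_i)$, and the measures of the components are given by $\nu_{p_i}$.

The curves with CM by $\mathcal O$ are the $\mathfrak a\otimes_{\mathcal O}E$, for $[\mathfrak a]\in\operatorname{Pic}(\mathcal O)$. Such a curve reduces to $\mathfrak a\otimes_{\mathcal O}\widetilde E_i=\mathfrak aR_i\otimes_{R_i}\widetilde E_i$. If the idele $t$ generates $\mathfrak a$, this reduction corresponds to the component containing $[z_i,t]$.

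Thus every function $\prod_i\mathrm{SS}_{p_i}\to\{\pm1\}$ is a function on $\prod_i Y(R_i)$ with $\|F\|=1$. The $B_i$ are definite and pairwise non-isomorphic, and $V\le P$. Apply Theorem 2 to the function that records the signs of the differences in Theorem 1. ∎

*Proof of the Corollary.* If $C_1$ is large, then $D$ is large and $h/P\ge D^{1/4}$. The bound in Theorem 1 is then at most $\exp(-c'\log D/\log\log D)$, with $c'=c'(n)>0$. The hypothesis gives
$$\frac{\log D}{\log\log D}\gg\frac{C_1}{\log C_1}\log P.$$
So the bound is at most $1/(2P)$ when $C_1$ is large enough. Each tuple has mass $\prod_i\nu_{p_i}(E_i)\ge1/P$, because $\#\operatorname{Aut}E_i\le24$. ∎

## 5. Mixing

In this section $-D$ is fundamental, so $\mathcal O$ is maximal. We write $\mathrm{Cl}=\operatorname{Pic}(\mathcal O)$. Genus theory gives $\#\mathrm{Cl}[2]\ll_\varepsilon D^\varepsilon$.

An integral ideal is *primitive* if no integer greater than $1$ divides it. Every fractional ideal is a rational multiple of a unique primitive ideal, called its primitive part.

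When an algebra is repeated, linked pairs can exist, and we must count them.

**Lemma 8.** *Let $R_1=R\subset B$ be an adapted maximal order, let $s\in\widehat K^\times$, and let $R_2=B\cap s\widehat Rs^{-1}$. The number of linked pairs for $(R_1,R_2)$ is $O_\varepsilon(D^{1+\varepsilon}M(s)^{-1/2})$.*

*Proof.* A linked pair comes with an integer $m=D\xi(\gamma_1)=D\xi(\gamma_2)$, where $0<m\le2D$ and $m\ne D$. We bound the number of pairs for each $m$, and then the number of possible $m$.

*Each $m$ arises from $O(D^\varepsilon)$ pairs.* Fix $\gamma=\alpha+\beta\mathbf j$ with $D\xi(\gamma)=m$. By Lemma 4(c), each pair with this value of $m$ has representatives such that
$$t^{-1}\gamma t'=\alpha t^{-1}t'+\beta t^{-1}\overline{t'}\,\mathbf j\in\widehat R^\times.$$
Let $\mathfrak f$ and $\mathfrak g\mathbf j$ be the projections of $R$ to $K$ and $K\mathbf j$. Then $\mathfrak f$ and $\mathfrak g$ are fractional ideals, and by (2) the numbers $D\,\mathrm N\mathfrak f$ and $D\lambda\,\mathrm N\mathfrak g$ are integers. Hence
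$$(\alpha t^{-1}t')\,\mathfrak f^{-1}\qquad\text{and}\qquad(\beta t^{-1}\overline{t'})\,\mathfrak g^{-1}$$
are integral ideals whose norms divide $m$ and $D-m$ respectively.

There are $O(D^\varepsilon)$ choices for these two ideals. They determine the classes $[t'/t]$ and $[tt']$, and so they determine the pair up to $\#\mathrm{Cl}[2]$ choices.

*A divisibility condition on $m$.* By Lemma 4(c), $\gamma_2=\tau\gamma_1\tau'$ with $\tau,\tau'\in K^\times$. Put
$$k=t^{-1}\gamma_1t',\qquad k'=s^{-1}t^{-1}\gamma_2t's.$$
Both lie in $\widehat R^\times$, and
$$k'=u^{-1}ku',\qquad\text{where } u=s/\tau,\quad u'=s\tau'.$$
The ideals $(u)$ and $(u')$ both lie in the class of $s$, and they have the same norm. We compare their primitive parts prime by prime. Inert primes do not occur in primitive ideals.

Suppose $p$ splits. Identify $R_p$ with $M_2(\mathbb Z_p)$ so that $K_p$ is diagonal, and write
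$$k_p=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad u_p=\operatorname{diag}(u_1,u_2),\qquad u'_p=\operatorname{diag}(u_1',u_2').$$
The matrices $u_p$ and $u_p'$ have the same elementary divisors. Let $e=|v_p(u_1/u_2)|$. There are two cases.

* If $v_p(u_1')=v_p(u_1)$, the two primitive parts agree at $p$. Integrality of the off-diagonal entries of $k_p'$ gives $p^e\mid bc$. By (1), $p^e\mid D-m$.
* Otherwise $v_p(u_1')=v_p(u_2)$, and the two primitive parts are conjugate at $p$. Integrality of the diagonal entries of $k_p'$ gives $p^e\mid ad$. By (1), $p^e\mid m$.

Suppose $p$ ramifies. The two primitive parts agree at $p$, because the norms agree. If $p$ is odd and the prime above $p$ divides them, then $\pi^{-1}k_p\pi\in R_p$, where $\pi=\sqrt{-D}$. Writing $k_p=\alpha_p+\beta_p\mathbf j$, we get
$$2\alpha_p=k_p+\pi^{-1}k_p\pi\in R_p\cap K_p=\mathcal O_p.$$
Thus $\xi(k_p)\in\mathbb Z_p$, and so $p\mid m$.

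It follows that the two primitive parts have the form $\mathfrak a\mathfrak b\mathfrak c$ and $\bar{\mathfrak a}\mathfrak b\mathfrak c$, where
$$\mathrm N\mathfrak a\mid m,\qquad\mathrm N\mathfrak b\mid D-m,$$
and $\mathfrak c$ is either trivial or a ramified prime above $2$. Comparing classes gives $[\mathfrak a]\in\mathrm{Cl}[2]$ and $[\mathfrak b]\in[s]\,\mathrm{Cl}[2]$. Also $2\,\mathrm N\mathfrak a\,\mathrm N\mathfrak b\ge M(s)$.

Therefore $m$ or $D-m$ is a nonzero multiple of the norm of a primitive ideal $\mathfrak d$, where $\mathfrak d$ lies in one of $O(D^\varepsilon)$ fixed classes and $(M(s)/2)^{1/2}\le\mathrm N\mathfrak d\le2D$.

*Counting the possible $m$.* A class contains $O(1+X/\sqrt D)$ primitive ideals of norm at most $X$. To see this, count the coprime pairs $(x_1,x_2)$ with $ax_1^2+bx_1x_2+cx_2^2\le X$, for the corresponding reduced form. At most two have $x_2=0$. The others exist only if $X\ge a$. They satisfy $1\le|x_2|\le2\sqrt{aX/D}$, and each $x_2$ allows $O(\sqrt{X/a})$ values of $x_1$.

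Summing dyadically, the number of possible $m$ is
$$\ll\sum_{\mathfrak d}\frac D{\mathrm N\mathfrak d}\ll D^{1+\varepsilon}\big(M(s)^{-1/2}+D^{-1/2}\big).$$
Since $M(s)\le\sqrt D$, the lemma follows. ∎

*Proof of Theorem 3.* Suppose first that all the relevant $M(s_i/s_j)$ exceed $D^\eta$. Pass to the adapted orders attached to the points $s_ix_i$. Then $V=O(1)$, and Lemmas 4(c) and 8 give $W\ll D^{1-\eta/2+\varepsilon}$. So $Z$ exceeds a fixed positive power of $D$, and Proposition 7 gives the last assertion.

For the general case, it suffices to test against products $f_1\otimes\cdots\otimes f_n$ of fixed, compactly supported Lipschitz functions. We group together the indices whose shifts are close.

*Grouping the indices.* The intervals $(D^\eta,D^{6n\eta}]$, for $\eta=(6n)^{-r}$ and $1\le r\le n^2$, are disjoint. For each $D$, choose one that contains none of the numbers $M(s_i/s_j)$.

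Write $i\sim j$ if $B_i=B_j$ and $M(s_i/s_j)\le D^\eta$. The function $M$ is submultiplicative and invariant under inversion. By the choice of $\eta$, the relation $\sim$ is therefore an equivalence relation. Inequivalent indices with the same algebra satisfy $M(s_i/s_j)>D^{6n\eta}$.

*One factor for each class.* Let $I$ be an equivalence class, with common data $B$, $R$ and $x=[z_\iota,g]$. Fix $i_0\in I$ and an idele representing $s_{i_0}$. For each $i\in I$, choose an idele representing $s_i$ such that $s_i/s_{i_0}$ generates an integral ideal of norm at most $D^\eta$. Put
$$u_i=\iota(s_i)g,\qquad R_I=B\cap\bigcap_{i\in I}u_i\widehat Ru_i^{-1}.$$

At a prime split in $K$, the local maximal orders being intersected lie in one apartment. At any other prime there are at most two of them, since $K_p^\times/\mathbb Q_p^\times\mathcal O_p^\times$ has order at most $2$. All of them contain $\iota(\mathcal O)$. So $R_I$ is an adapted Eichler order. Its level is at most $D^{|I|\eta}$, and hence $V(R_I)\ll D^{2|I|\eta}$.

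The formula
$$F_I([w,g'])=\prod_{i\in I}f_i([w,g'u_i])$$
defines a function on $Y(R_I)$ with $\|F_I\|=O(1)$. It satisfies $F_I([z_\iota,\iota(t)])=\prod_{i\in I}f_i(ts_ix_i)$.

Apply Proposition 7 to $\bigotimes_IF_I$ on $\prod_IY(R_I)$. Here $V\ll D^{2n\eta}$. A pair that is linked for two of the orders $R_I$ is also linked for the corresponding maximal orders $B\cap u_{i_0}\widehat Ru_{i_0}^{-1}$, which contain them. So Lemmas 4(c) and 8 give $h+W\le D^{1-3n\eta+o(1)}$. Thus $Z\ge D^{n\eta-o(1)}$. As $\eta$ is bounded below in terms of $n$, we obtain
$$\frac1h\sum_t\prod_{i=1}^nf_i(ts_ix_i)=\prod_I\nu(F_I)+o(1).\tag{10}$$

*The integrals $\nu(F_I)$.* Passing to subsequences, we may assume that the partition into classes $I$ is constant. Let $\mathbf G$ be the projective unit group of $B$. Viewing the $f_i$ as functions on $\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)$, we have
$$\nu(F_I)=\int_{\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)}\prod_{i\in I}f_i(g'u_i)\,dg'.$$

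The multiple mixing theorem of Gorodnik–Takloo-Bighash–Tschinkel [GTT, Theorem 4.1] applies to continuous, compactly supported, $\widehat R^\times$-invariant functions $f_i$. It says that this integral tends to $\prod_{i\in I}\nu(f_i)$, provided that $u_i^{-1}u_j$ leaves every compact subset of $\mathbf G(\mathbb A)$ for all $i\ne j$ in $I$. In general the theorem is stated on the common kernel of the automorphic characters trivial on $\widehat R^\times$. Here that kernel is all of $\mathbf G(\mathbb A)$, because $\operatorname{Nr}\widehat R^\times=\widehat{\mathbb Z}^\times$.

It remains to check that $u_i^{-1}u_j=g^{-1}\iota(s_j/s_i)g$ leaves every compact set. Scale $s_j/s_i$ by a rational number so that it generates a primitive ideal $\mathfrak n$. Then $u_i^{-1}u_j$ is represented by an element of $\widehat R$ that is divisible by no integer greater than $1$. Its reduced norm is a unit times
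$$\mathrm N\mathfrak n\ge M(s_j/s_i)\to\infty.$$
A compact subset of $\mathbf G(\mathbb A_f)$ meets only finitely many cosets of $\widehat R^\times$, so the norms of such representatives are bounded on it. The condition therefore holds.

Hence the right side of (10) tends to $\prod_i\nu(f_i)$, and the theorem follows. ∎
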